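\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{stateintro}{Theorem}
\renewcommand{\thestateintro}{\Alph{stateintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quesintro}{Question}
\renewcommand{\thequesintro}{\Roman{quesintro}}

\newcommand{\CG}{\mathcal G}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\supp}{\operatorname{supp}}
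\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\cu}[1]{\langle #1\rangle}

\begin{document}

\title[$\CZ$-stability in finite dimension]{$\CZ$-stability for amenable \'etale groupoids of finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ma and Wu proved that minimal almost elementary \'etale groupoids have tracially $\CZ$-stable reduced $C^*$-algebras. We show that for amenable groupoids with finite-dimensional unit space, neither almost elementariness nor minimality has to be assumed. If such a groupoid is principal, or more generally almost principal, then its twisted $C^*$-algebras are $\CZ$-stable exactly when no orbit has an isolated point. In particular, a separable nuclear $C^*$-algebra with a diagonal of finite-dimensional spectrum is $\CZ$-stable if and only if it has no elementary ideal-quotient.

The proof rests on a comparison theorem which allows arbitrary isotropy. It also shows that, for minimal amenable groupoids of finite dimension, almost elementariness is merely a condition on the isotropy. Two examples on the Cantor set show that amenability and the condition on the isotropy cannot be dropped. One of them is almost finite, so the conclusion of Ma and Wu's theorem cannot be raised to $\CZ$-stability.
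\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\'Etale groupoids supply coordinates for a large class of $C^*$-algebras. A basic problem is to decide from the groupoid whether its algebra absorbs the Jiang--Su algebra $\CZ$, since for simple separable nuclear algebras this is the property on which classification hinges. Building on the almost finiteness of Matui \cite{Mat} and Kerr \cite{Kerr}, Ma and Wu introduced \emph{almost elementary} groupoids. Their main theorem \cite[Theorem~13.11]{MW} says that if $\CG$ is minimal and almost elementary, with compact infinite unit space, then $C_r^*(\CG)$ is tracially $\CZ$-stable. When $\CG$ is also amenable and second countable, $\CZ$-stability follows.

Almost elementariness is the conjunction of a measure-theoretic tiling property and groupoid strict comparison \cite[Theorem~8.13]{MW}. The second half has recently been established in dimension zero. Glasner and Liu \cite{GL} proved comparison for actions of amenable groups on compact zero-dimensional spaces, and deduced $\CZ$-stability for their free minimal actions on finite-dimensional spaces. Elek and Tim\'ar \cite{ET} treated minimal principal amenable ample groupoids, and Liu, Ma and Wu \cite{LMW} obtained comparison for all minimal amenable ample groupoids. For groupoids that are not ample, the measure-theoretic half was studied by Elliott and Niu \cite{EN} and by Lu \cite{Lu}, but comparison remains a hypothesis in Lu's characterization of almost elementariness. It can fail in infinite dimension, by an example of Keuppens and Mart\'inez \cite{KM}. This leaves three natural questions.

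\begin{quesintro}\label{q:auto}
Which minimal amenable groupoids of finite dimension are almost elementary?
\end{quesintro}

\begin{quesintro}\label{q:min}
What is the criterion for $\CZ$-stability when minimality is dropped?
\end{quesintro}

The $\CZ$-stability results above all concern simple algebras. Without minimality, a remainder has to be small relative to the ideal under consideration, and the relevant invariant measures may be unbounded.

\begin{quesintro}\label{q:up}
Does every minimal almost elementary groupoid have a $\CZ$-stable reduced $C^*$-algebra?
\end{quesintro}

We answer these questions under the following convention.
\begin{description}
\item[Assumption] Groupoids are second countable, locally compact, Hausdorff and \'etale. Their unit spaces need not be compact. The \emph{dimension} of a groupoid is the covering dimension of its unit space.
\end{description}

We call $\CG$ \emph{almost principal} if its reductions to closed invariant sets are effective and its isotropy is null for invariant measures (Definition~\ref{def:ap}). Principal groupoids have this property, and so do minimal almost elementary ones. Our main result answers Question~\ref{q:min}.

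\begin{stateintro}[Theorem~\ref{thm:main}]\label{A}
Let $\CG$ be an amenable, almost principal groupoid of finite dimension, and let $\Sigma$ be a twist over $\CG$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item no orbit of $\CG$ has an isolated point;
\item $C_r^*(\CG,\Sigma)$ is pure;
\item $C_r^*(\CG,\Sigma)$ is $\CZ$-stable.
\end{enumerate}
\end{stateintro}

Our work lies in proving (ii). The passage from (ii) to (iii) uses an absorption theorem from the recent preprint \cite{OAI}, recalled as Theorem~\ref{thm:OAI}. That preprint is not needed when $\CG$ is minimal, the unit space is compact and the twist is trivial. For principal groupoids the theorem has a purely $C^*$-algebraic form.

\begin{stateintro}[Corollary~\ref{cor:diag}]
A separable nuclear $C^*$-algebra with a $C^*$-diagonal of finite-dimensional spectrum is $\CZ$-stable if and only if it has no nonzero elementary ideal-quotient.
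\end{stateintro}

The dynamical core of the proof needs no assumption on the isotropy.

\begin{stateintro}[Theorem~\ref{thm:comp}]\label{C}
Let $\CG$ be an amenable groupoid of finite dimension in which no orbit has an isolated point. Let $V$ be an open set of units and $D$ a compact subset of its saturation $W$. If there is $c<1$ with $\mu(D)\le c\,\mu(V)$ for all invariant Radon measures $\mu$ on $W$, then $D$ is subequivalent to $V$.
\end{stateintro}

In particular, minimal amenable groupoids with compact finite-dimensional unit space have groupoid strict comparison. This settles the finite-dimensional cases of Problems XXXII(2) and XXXIII of \cite{STW}, whose zero-dimensional cases are in \cite{ET,LMW}. It also answers Question~\ref{q:auto}.

\begin{stateintro}[Theorem~\ref{thm:AE}]
A minimal amenable groupoid with compact, infinite, finite-dimensional unit space is almost elementary if and only if it is almost principal.
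\end{stateintro}

One would like to remove the three hypotheses of Theorem~\ref{A}. Finite dimension cannot be removed, because of the minimal homeomorphisms of Giol and Kerr \cite{GK}. We show that the other two cannot be removed either. The first example gives a negative answer to Question~\ref{q:up}.

\begin{stateintro}[Theorems~\ref{thm:ex1} and~\ref{thm:ex2}]
There are minimal groupoids $\CG_1$ and $\CG_2$ on the Cantor set whose reduced $C^*$-algebras are not $\CZ$-stable, such that $\CG_1$ is principal and almost finite, and $\CG_2$ is effective and amenable.
\end{stateintro}

Theorem~\ref{A} says nothing about almost elementary groupoids that are nonamenable or of infinite dimension, to which \cite{MW} still applies. We have also been unable to decide whether minimal amenable \emph{group actions} on infinite-dimensional spaces have comparison.

Several ingredients come from earlier work. We replace clopen sets by sets whose boundaries meet each orbit in boundedly many points. This follows the general position arguments of Lindenstrauss \cite{Lin} and Szab\'o \cite{Sz}, and their use by Kerr and Szab\'o \cite{KS}. The implication $3a\le 2b\Rightarrow a\le b$, and its use to absorb remainders, are due to Glasner and Liu \cite{GL}, and to Liu, Ma and Wu \cite{LMW} for ample groupoids. We prove the version we need by ordering a free group, a device reminiscent of \cite{Min}. Our tilings come from the argument of Connes, Feldman and Weiss \cite{CFW}, of which uniform versions appear in \cite{ET,EN}. Approximating Cuntz classes by diagonal ones is in the spirit of \cite{ABBL}. The two examples are groupoid forms of constructions of D\u{a}d\u{a}rlat \cite{Dad} and Niu--Wang \cite{NW}, and of Villadsen \cite{Vil}.

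Section~\ref{sec:pre} fixes notation. Sections~\ref{sec:thin} and~\ref{sec:match} develop tame sets and their matchings, and Section~\ref{sec:comp} proves comparison. Section~\ref{sec:castle} constructs castles and characterizes almost elementariness. The main theorem is proved in Section~\ref{sec:Z}, and Section~\ref{sec:ex} contains the examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Groupoids}
We write $X$ for the unit space of $\CG$, which is clopen in $\CG$, and we put $\CG_x=s^{-1}(x)$ and $\CG^x=r^{-1}(x)$. For $B\subseteq\CG$ and $V\subseteq X$ let $B\cdot V=r(BV)$. Thus $\CG\cdot V$ is the saturation of $V$, and a bisection $B$ acts by $x\mapsto B\cdot x$. The fibres of a compact subset of $\CG$ have bounded cardinality.

For an open invariant set $W\subseteq X$, let $\Inv(W)$ be the set of invariant Radon measures on $W$, viewed as Borel measures on $X$ that vanish off $W$. They satisfy the \emph{mass transport} identity
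\[
\int\sum_{\gamma\in\CG^x}f(\gamma)\,d\mu(x)=\int\sum_{\gamma\in\CG_z}f(\gamma)\,d\mu(z)\qquad(f\ge0\text{ Borel}).
\]
For compact $X$, the invariant probability measures form the set $M(\CG)$.

The groupoid $\CG$ is \emph{amenable} \cite{ADR} if for every compact $K\subseteq\CG$ and $\eps>0$ there is $p\in C_c(\CG)_+$ whose sum over each $\CG^x$ is at most $1$, and such that
\begin{equation}\label{eq:reiter}
\sum_{\gamma\in\CG^x}p(\gamma)=1\quad(x\in s(K)\cup r(K)),\qquad
\sum_{\gamma\in\CG^{s(k)}}|p(k\gamma)-p(\gamma)|<\eps\quad(k\in K).
\end{equation}

We say that $\CG$ has \emph{perfect orbits} if no orbit has an isolated point in its relative topology. Then an orbit that meets an open set meets it in infinitely many points. A minimal groupoid with compact infinite unit space has perfect orbits: an isolated point of a dense orbit is isolated in $X$, and its translates would form an open cover of $X$ by singletons.

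\begin{defn}\label{def:ap}
For compact $L\subseteq\CG$, let $I(L)$ be the compact set of units $x$ such that $s(\gamma)=r(\gamma)=x$ for some $\gamma\in L\setminus X$. We call $\CG$ \emph{almost principal} if
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\CG|_F$ is effective for every closed invariant set $F\subseteq X$, and
\item\label{P2} $\mu(I(L))=0$ for all compact $L$, all open invariant $W$ and all $\mu\in\Inv(W)$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:P1}
If \ref{P1} holds, then $\CG\cdot(V\setminus I(L))=\CG\cdot V$ for all open $V\subseteq X$ and compact $L\subseteq\CG$.
\end{lem}

\begin{proof}
The set $F=X\setminus\CG\cdot(V\setminus I(L))$ is closed and invariant, and $F\cap V\subseteq I(L)$. Write $L\setminus X$ as a finite union of compact sets $L_i$, each inside an open bisection $B_i$ disjoint from $X$. If $F\cap V\ne\varnothing$, one of the closed sets $I(L_i)$ contains a nonempty relatively open subset $N$ of $F$. Then $B_iN$ is an open set of nontrivial isotropy in $\CG|_F$, contrary to \ref{P1}.
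\end{proof}

Fix an arbitrary open cover $\mathcal U$ of $\CG$, and call a bisection \emph{small} if it lies in a member of $\mathcal U$. Our results on the following relation hold for every choice of $\mathcal U$.

\begin{defn}
For compact $D\subseteq X$ and open $V\subseteq X$, we write $D\prec V$ if there are small open bisections $B_1,\dots,B_n$ whose sources cover $D$ and whose ranges are pairwise disjoint subsets of $V$.
\end{defn}

This implies the subequivalence of \cite[Definition~7.1]{MW}, as witnessed by $\bigcup_iB_i^{-1}$. For a group action and the obvious cover $\mathcal U$, it is the relation used in \cite{Kerr}.

The \emph{stabilization} of $\CG$ is its product with the pair groupoid on $\N$. Amenability, dimension, perfect orbits, \ref{P1} and \ref{P2} pass to it, and likewise to products with finite pair groupoids.

\subsection{$C^*$-algebras}
Let $\Sigma$ be a twist over $\CG$ and $A=C_r^*(\CG,\Sigma)$; see \cite{Ren}. Elements of $A$ are continuous sections of a line bundle over $\CG$. The norm is the supremum over the regular representations $\pi_x$ on the square-summable sections over $\CG_x$. The expectation $E\colon A\to C_0(X)$ is restriction to $X$. For sections supported in a fixed compact set, the norm is dominated by a multiple of the supremum norm. The algebra $A$ is nuclear if and only if $\CG$ is amenable \cite{Tak}. Whenever a twist is present, we choose $\mathcal U$ so that the line bundle is trivial over its members.

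\begin{lem}\label{lem:fejer}
Let $\CG$ be amenable, $a\in A_+$ and $\Omega=\{x:E(a)(x)>0\}$. For every $\eps>0$ there is $h\in C_c(\Omega)$ with $0\le h\le1$ and $\|a-hah\|<\eps$.
\end{lem}

\begin{proof}
For $p$ as in \eqref{eq:reiter} put $k(\gamma)=\sum_{\zeta\in\CG^{s(\gamma)}}\sqrt{p(\gamma\zeta)p(\zeta)}$. In each $\pi_x$, pointwise multiplication by $k$ is Schur multiplication by a Gram matrix of vectors of norm at most $1$, so it is contractive. As $K$ grows and the tolerance shrinks, $k\to1$ uniformly on compact sets. Hence the pointwise products $ka$ converge to $a$ in norm. Since $|a(\gamma)|^2\le E(a)(s(\gamma))E(a)(r(\gamma))$, the compactly supported section $ka$ vanishes off $\CG|_\Omega$. So $h(ka)h\to ka$ as $h$ runs through an approximate unit of $C_0(\Omega)$ in $C_c(\Omega)$.
\end{proof}

We write $\Cu(A)$ for the Cuntz semigroup and $\ll$ for its way-below relation. We use the standard facts $(v^*v-\delta)_+\sim(vv^*-\delta)_+$ and $[y+y']\le[y]+[y']$, together with
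\begin{equation}\label{eq:cu}
c-\delta\le y\ \Longrightarrow\ (c-\delta)_+\precsim y\qquad(c=c^*,\ y\ge0,\ \delta\ge0).
\end{equation}
For open $V\subseteq X$, let $\cu V\in\Cu(A)$ be the class of a strictly positive element of $C_0(V)$.

The semigroup $\Cu(A)$ is \emph{almost unperforated} if $nx\le my$ with $n>m$ implies $x\le y$. It is \emph{almost divisible} if for $x'\ll x$ and $N\ge1$ there is $y$ with $Ny\le x$ and $x'\le(N+1)y$. It is \emph{fully} almost divisible if one can take $x'=x$ here. The algebra $A$ is \emph{pure} if $\Cu(A)$ is almost unperforated and almost divisible. Every $\CZ$-stable algebra is pure; see \cite{Ror} and \cite[Proposition~5.2]{APTV}.

\begin{thm}[\cite{OAI}]\label{thm:OAI}
A separable nuclear $C^*$-algebra whose Cuntz semigroup is almost unperforated and fully almost divisible is $\CZ$-stable.
\end{thm}

\section{Thin sets and tame sets}\label{sec:thin}

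In this section we find a substitute for compact open sets. From here to the end of Section~\ref{sec:Z} we assume $d=\dim X<\infty$.

\begin{defn}
A set $T\subseteq X$ is \emph{thin} if it is compact and there is $k$ such that every orbit contains at most $k$ points of $T$. A set $\beta\subseteq\CG$ is \emph{tame} if it is relatively compact and $s(\partial\beta)$ is thin.
\end{defn}

\begin{lem}\label{lem:basis}
There are relatively compact open sets $B_n\subseteq X$, $n\in\N$, which form a basis even after finitely many indices are deleted, such that $\sum_n|\omega\cap\partial B_n|\le d$ for every orbit $\omega$.
\end{lem}

\begin{proof}
Choose compact sets $C_n$ inside relatively compact open sets $O_n$, such that for each $x$ and each neighbourhood $N$ of $x$ there are infinitely many $n$ with $x\in C_n\subseteq O_n\subseteq N$. Let $\mathcal F_n$ be the nonempty open set of all $f\in C_b(X,\R)$ with $\inf_{C_n}f>0>\sup_{X\setminus O_n}f$. The product $\prod_n\mathcal F_n$ is completely metrizable.

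Consider a compact set $C\subseteq X$, open bisections $S_0,\dots,S_d$ whose sources contain $C$, and indices $n_0,\dots,n_d$. Assume that $S_j\cdot C$ and $S_l\cdot C$ are disjoint whenever $j\ne l$ and $n_j=n_l$. Send $(f_n)$ to the function
\[
C\to\R^{d+1},\qquad x\mapsto\bigl(f_{n_j}(S_j\cdot x)\bigr)_{j}.
\]
This is an open continuous map, by Tietze's theorem and the open mapping theorem. Since $\dim C\le d$, the functions omitting $0$ form a dense open subset of $C(C,\R^{d+1})$ \cite[Chapter~VI]{HW}. Countably many choices of $(C,S_j,n_j)$ suffice to detect every $(d+1)$-tuple of distinct pairs $(x_j,n_j)$ with all $x_j$ in one orbit. By Baire's theorem there is $(f_n)$ such that no such tuple has $f_{n_j}(x_j)=0$ for all $j$. Put $B_n=\{f_n>0\}$.
\end{proof}

\begin{rem}\label{rem:tame}
For compact $C\subseteq\CG$, the set $s(C)$ is thin if and only if $r(C)$ is. For relatively compact sets we have $\partial s(\beta)\subseteq s(\partial\beta)$ and $\partial(\beta\beta')\subseteq(\partial\beta)\cl{\beta'}\cup\cl\beta(\partial\beta')$. So tame sets are closed under finite unions, differences, products, inverses, $s$ and $r$. Consequently, any set defined by a rule that inspects finitely many tame sets along finitely many tame bisections is tame. We use this without further comment.

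By Lemma~\ref{lem:basis}, the open tame sets form a basis of $\CG$. So every tame set is a finite disjoint union of tame sets whose closures lie in small open bisections. Also, for tame $K$, the function $p$ in \eqref{eq:reiter} can be replaced by a \emph{tame function}, meaning one with finitely many values and tame nonzero level sets. Indeed, approximate $p$ uniformly and renormalize over $s(K)\cup r(K)$.
\end{rem}

The next lemma replaces the arbitrarily small open sets that minimality would provide.

\begin{lem}\label{lem:tower}
Suppose that $\CG$ has perfect orbits. Let $V\subseteq X$ be open, $D\subseteq\CG\cdot V$ compact and $M\ge1$. There are an open tame set $O\subseteq X$ with $D\subseteq\CG\cdot O$ and open bisections $S_1\subseteq X$, $S_2,\dots,S_M$, whose sources contain $\cl O$, such that the sets $S_j\cdot\cl O$ are pairwise disjoint subsets of $V$.
\end{lem}

\begin{proof}
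The orbit of each point of $D$ meets $V$ in an infinite set. So $D$ is a finite union of compact sets $D_i$ with the following property. There are open bisections $S^i_{l,j}$, for $0\le l\le Md$ and $1\le j\le M$, with a common source $N_i\supseteq D_i$ and pairwise disjoint ranges in $V$.

We treat the $D_i$ in turn, building \emph{towers}. A tower consists of a base and its $M$ images, called levels, under $S^i_{l,1},\dots,S^i_{l,M}$ for some $i$ and $l$. Each base will be a finite union of sets $B_n$ from Lemma~\ref{lem:basis} with closures in $N_i$, and no index $n$ will be used twice. The closures of all levels will be pairwise disjoint.

Let $Z$ be the union of the closed levels built before step $i$. Let $D_i'$ be the compact set of points of $D_i$ whose orbit misses all the open levels. Such an orbit meets $Z$ only in images of boundary points of the bases, hence in at most $Md$ points. So $D_i'$ is covered by the open sets
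\[
N_{i,l}=\{x\in N_i:S^i_{l,j}\cdot x\notin Z\text{ for all }j\},\qquad0\le l\le Md.
\]
Cover $D_i'$ by finitely many unused $B_n$, each assigned to an $l$ with $\cl{B_n}\subseteq N_{i,l}$. Use the union of those assigned to $l$ as the base of a new tower. The closed levels remain disjoint, and $D_i$ now lies in the saturation of the open levels.

Finally, let $O$ be the union of all first levels. Let $S_j$ carry a sufficiently small neighbourhood of each closed first level to a neighbourhood of the $j$-th level of the same tower.
\end{proof}

\begin{lem}\label{lem:thin}
Suppose that $\CG$ has perfect orbits and that $T$ is thin.
\begin{enumerate}
\item $\mu(T)=0$ for every open invariant $W$ and $\mu\in\Inv(W)$.
\item If $V$ is open and $T\subseteq\CG\cdot V$, then $T\prec V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let each orbit contain at most $k$ points of $T$.

(1) By inner regularity we may assume that $T$ lies in an open set $V$ with compact closure in $W$. Take $O$ from Lemma~\ref{lem:tower}, with $D=T$. Moving $T$ into $O$ by finitely many Borel bisections gives $\mu(T)\le k\mu(O)\le k\mu(V)/M$, and $M$ is arbitrary.

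(2) Put $M=k(d+1)$. Apply Lemma~\ref{lem:tower} with $M^2$ bisections $S_{m,q}$, where $1\le m,q\le M$. Since $\dim T\le d$, we can cover $T$ by finitely many compact sets $T_i\subseteq T$, with no point in more than $d+1$ of them, and choose open bisections $A_i$ such that $T_i\subseteq s(A_i)$, $r(A_i)\subseteq O$, and every $S_{m,q}A_i$ is small.

No point lies in more than $M$ of the compact sets $A_i\cdot T_i$. Choose $\varphi_i\in C_c(r(A_i))_+$ equal to $1$ on $A_i\cdot T_i$, with at most $M$ of these functions nonzero at any point. For a set $\sigma$ of between $1$ and $M$ indices, put
\[
O_\sigma=\bigl\{y:\varphi_i(y)>0\text{ and }\varphi_i(y)>\varphi_j(y)\text{ for all }i\in\sigma,\ j\notin\sigma\bigr\}.
\]
These sets are open, those with the same $|\sigma|$ are disjoint, and $A_i\cdot T_i\subseteq\bigcup_{\sigma\ni i}O_\sigma$. When $i$ is the $q$-th element of $\sigma$, use the bisection $S_{|\sigma|,q}\,O_\sigma A_i$. These bisections witness $T\prec V$.
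\end{proof}

\section{Matchings of tame sets}\label{sec:match}

In this section $\CG$ is amenable. A \emph{tame injection} from $P$ to $Q$ is a tame set of arrows which $s$ maps bijectively onto $P$ and $r$ maps injectively into $Q$. Let $S(\CG)$ be the monoid of tame sets of units of the stabilization, modulo tame bijections, with disjoint union as addition. Then $[P]\le[Q]$ means that there is a tame injection from $P$ to $Q$. If $Q$ is open and $\cl P\subseteq\CG\cdot Q$, compactness gives $[P]\le C[Q]$ for some $C\in\N$. For the rest of this section we replace $\CG$ by its stabilization.

Suppose that $m[P]\le2[Q]$. Then each \emph{half-edge} $(x,i)\in P\times\{1,\dots,m\}$ is assigned a sign and an arrow $\kappa_i(x)$ from $x$ into $Q$, in a tame way. No two half-edges have the same sign and the same endpoint. We build a graph with vertex set $P$ whose edges are points of $Q$.
\begin{itemize}
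\item A point hit by $(x,i)$ with sign $+$ and by $(x',i')$ with sign $-$ is an edge from $x$ to $x'$. It has label $(i,i')$ and arrow $\kappa_{i'}(x')^{-1}\kappa_i(x)$.
\item A point hit only by $(x,i)$ is a loop at $x$, with label $i$ and a unit as its arrow.
\end{itemize}
If each vertex of a tame set $P'$ tamely chooses an incident edge, and no edge is chosen twice, then $[P']\le[Q]$.

Let $F$ be the free group on the labels, and fix a left-invariant total order on $F$. A reduced word $w$ can be read from a vertex $x$ in at most one way, with inverse letters traversing edges backwards. If it can be read, we call $w$ a \emph{walk} from $x$. We write $xw$ for its endpoint and $\gamma_w(x)$ for the resulting arrow from $x$ to $xw$. Walks may be concatenated and reduced. At least $m$ one-letter walks leave every vertex.

\begin{lem}\label{lem:order}
Let $P'\subseteq P$ be tame and $n\ge1$. Let $Z$ be the set of $x\in P'$ such that $w>1$ for every nontrivial walk $w$ from $x$ of length at most $n$ inside $P'$. Then the vertices of $P'\setminus Z$ can tamely choose distinct incident edges with both ends in $P'$.
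\end{lem}

\begin{proof}
For $x\in P'\setminus Z$, the least walk from $x$ of length at most $n$ inside $P'$ is nontrivial. Let $x$ choose its first edge. Suppose that $x\ne x'$ choose the same edge. Their least walks are then reduced words $gv$ and $g^{-1}v'$. Now $v'$ is a competing walk from $x$, and $v$ is one from $x'$. So $gv\le v'$ and $g^{-1}v'\le v$. By left invariance $v'=gv$, which is impossible because $g^{-1}v'$ is reduced.
\end{proof}

\begin{lem}\label{lem:two}
If $2a\le2b$ in $S(\CG)$ and $n\ge1$, there is $e$ with $a\le b+e$ and $ne\le a$.
\end{lem}

\begin{proof}
Let $a=[P]$ and $b=[Q]$. Apply Lemma~\ref{lem:order} to $P'=P$ with length $2n$, and put $e=[Z]$. Then $a\le b+e$.

Suppose that walks $v$ from $z\in Z$ and $v'$ from $z'\in Z$, of length at most $n$, have the same endpoint. Then $vv'^{-1}$ is a walk from $z$ and its inverse is a walk from $z'$. They cannot both exceed $1$, so $v=v'$ and $z=z'$. Since $m=2$, there are walks of every length from each vertex. Sending $(z,j)$ to the endpoint of the least walk of length $j$ from $z$, for $1\le j\le n$, shows that $ne\le a$.
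\end{proof}

\begin{lem}[cf.\ \cite{GL,LMW}]\label{lem:three}
If $3a\le2b$ in $S(\CG)$, then $a\le b$.
\end{lem}

\begin{proof}
Form the graph above with $m=3$. Take a tame function $p$ satisfying \eqref{eq:reiter} with $\eps=1/2$, for a tame symmetric set $K$ containing $P$ and the arrows of all edges. Let $N$ bound the cardinalities of the sets $\CG_z\cap\supp p$.

Let $P_0$ be the set of vertices from which there is a nontrivial walk of length at most $2N$ whose arrow is a unit. Conjugating such a walk shows that all its vertices lie in $P_0$. Both the walk and its inverse start at the same vertex, and one of them is less than $1$. So by Lemma~\ref{lem:order}, all vertices of $P_0$ can choose distinct edges with both ends in $P_0$.

Now let $x\in P\setminus P_0$, and let $\gamma\in\CG^x$ with $p(\gamma)>0$. Let $\mathcal T(x,\gamma)$ be the set of walks $w$ from $x$ such that $p(\gamma_v(x)\gamma)>0$ for every initial segment $v$ of $w$. Distinct walks from $x$ of length at most $N$ have distinct arrows. As $\mathcal T(x,\gamma)$ is closed under initial segments, it has at most $N$ elements. Let $\rho(x,\gamma)$ be the least of them. At least three letters leave $x$, so one of them, $g$, satisfies
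\[
\sum\{p(\gamma):\rho(x,\gamma)\text{ begins with }g\}\le1/3.
\]
Let $x$ choose the edge given by the least such letter. This rule is tame, and the edge was not chosen by a vertex of $P_0$.

Suppose that distinct $x,x'\notin P_0$ choose the same edge, with letters $g$ and $g^{-1}$, and put $k=\gamma_g(x)$. If $p(\gamma)$ and $p(k\gamma)$ are both positive, then $\mathcal T(x,\gamma)=g\,\mathcal T(x',k\gamma)$. Hence $\rho(x,\gamma)=g\,\rho(x',k\gamma)$. So either $\rho(x,\gamma)$ begins with $g$, or $\rho(x',k\gamma)$ begins with $g^{-1}$. It follows that $\sum_{\gamma\in\CG^x}\min\{p(\gamma),p(k\gamma)\}\le2/3$. But by \eqref{eq:reiter} this sum exceeds $3/4$.
\end{proof}

\begin{prop}\label{prop:cancel}
If $(k+1)a\le kb$ and $a\le Ct$ in $S(\CG)$ for some $k,C\ge1$, then $a\le b+t$.
\end{prop}

\begin{proof}
The inequality $ma\le mb$ holds for $m=k$ and $m=k+1$, hence for all large $m$. In particular it holds for some $m=2^l$.

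We claim that $2^la\le2^lb$ implies, for each $n$, the existence of $e$ with $a\le b+e$ and $ne\le(2^l-1)a$. This is trivial for $l=0$. For $l>0$, Lemma~\ref{lem:two} gives $e_1$ with $ne_1\le2^{l-1}a$ and $2^{l-1}a\le2^{l-1}(b+e_1)$. The claim follows by induction, with $b+e_1$ in place of $b$.

Choose $j$ with $2^j\ge2^lC$ and take $n=3^j$. Then $3^je\le2^jt$, and $j$ applications of Lemma~\ref{lem:three} give $e\le t$.
\end{proof}

\section{Groupoid strict comparison}\label{sec:comp}

We now pass from tame sets to open sets. A \emph{state} on $S(\CG)$ is a monoid homomorphism $\nu\colon S(\CG)\to[0,\infty]$. Every invariant measure defines one. We use the following criterion \cite[Proposition~2.1]{OPR}: if $a\le Cb$ for some $C$, and $\nu(a)<1$ for all states with $\nu(b)=1$, then $(k+1)a\le kb$ for some $k$.

\begin{lem}\label{lem:reg}
Let $V\subseteq X$ be open, $W=\CG\cdot V$, and $D\subseteq W$ compact. Let $0\le c<c'$, and suppose that $\mu(D)\le c\mu(V)$ for all $\mu\in\Inv(W)$ with $\mu(V)<\infty$. Then there are open tame sets $P\supseteq D$ and $Q$ such that $\cl Q\subseteq V$, $\cl P\subseteq\CG\cdot Q$, and $\nu[P]\le c'\nu[Q]$ for every state $\nu$.
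\end{lem}

\begin{proof}
Choose decreasing open tame sets $P_n\supseteq D$ with $\bigcap\cl{P_n}=D$, and increasing open tame sets $Q_n$ with $\cl{Q_n}\subseteq V=\bigcup Q_n$. We may assume $\cl{P_1}\subseteq\CG\cdot Q_1$.

If the lemma fails, there are states with $\nu_n[P_n]>c'\nu_n[Q_n]$. Since $[P_n]\le C[Q_1]$ for some $C$, we may normalize so that $\nu_n[P_n]=1$. An ultrafilter limit $\nu$ of these states satisfies $\nu[P_n]\ge1$ and $\nu[Q_n]\le1/c'$ for all $n$. Hence $\nu$ is finite on tame sets with closure in $W$.

Functions in $C_c(W)$ are uniform limits of tame functions supported in a fixed compact subset of $W$. So integration against $\nu$ defines a measure $\mu\in\Inv(W)$, and $\mu(R^\circ)\le\nu[R]\le\mu(\cl R)$ for every tame $R$ with closure in $W$. Therefore $\mu(D)\ge1$ and $\mu(V)\le1/c'$, a contradiction.
\end{proof}

\begin{thm}\label{thm:comp}
Let $\CG$ be an amenable groupoid of finite dimension with perfect orbits. Let $V\subseteq X$ be open and $D\subseteq\CG\cdot V$ compact. If there is $c\in(0,1)$ such that $\mu(D)\le c\mu(V)$ for all $\mu\in\Inv(\CG\cdot V)$, then $D\prec V$.
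\end{thm}

\begin{proof}
Choose $M\ge3$ with $c<1-2/M$. Apply Lemma~\ref{lem:tower} and put $O_j=S_j\cdot O$. The open set $V'=V\setminus(\cl{O_1}\cup\cl{O_2})$ contains $\cl{O_3}$, so it has the same saturation as $V$. Moreover $\mu(V')\ge(1-2/M)\mu(V)$ for every invariant measure $\mu$.

Lemma~\ref{lem:reg}, applied to $D$ and $V'$, gives open tame sets $P\supseteq D$ and $Q\subseteq V'$, and a constant $c'<1$, with $\cl P\subseteq\CG\cdot Q$ and $\nu[P]\le c'\nu[Q]$ for all states. Shrinking $P$, we may also assume $\cl P\subseteq\CG\cdot O$. Thus $(k+1)[P]\le k[Q]$ and $[P]\le C[O_1]$ for some $k$ and $C$. By Proposition~\ref{prop:cancel}, there is a tame injection from $P$ into $Q\cup O_1$.

Partition this injection into tame sets $\beta_i$ whose closures lie in small open bisections. The interiors of the $\beta_i$ have disjoint ranges in $Q\cup O_1$. Their sources cover $D$ apart from the thin set $T=\bigcup_i\partial s(\beta_i)$. Since $T\subseteq\cl P\subseteq\CG\cdot O_2$, Lemma~\ref{lem:thin} gives $T\prec O_2$. As $O_2$ is disjoint from $Q\cup O_1$, we conclude that $D\prec V$.
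\end{proof}

\begin{cor}\label{cor:comp}
Let $\CG$ be minimal and amenable, with compact finite-dimensional unit space. Then $\CG$ has groupoid strict comparison. That is, if $U$ and $V$ are nonempty open sets with $\mu(U)<\mu(V)$ for all $\mu\in M(\CG)$, then $D\prec V$ for every compact $D\subseteq U$.
\end{cor}

\begin{proof}
For finite $X$ this is a matter of counting. Otherwise $\CG$ has perfect orbits. The function $\mu\mapsto\mu(V)-\mu(D)$ is positive and lower semicontinuous on the compact set $M(\CG)$, so it is bounded below by some $\delta\in(0,1)$. Apply Theorem~\ref{thm:comp} with $c=1-\delta$.
\end{proof}

\section{Castles and almost elementariness}\label{sec:castle}

This section provides the finite approximations used in the main theorem.

\begin{defn}
A \emph{tame castle} is a finite family of tame sets $P_\alpha\subseteq X$, called \emph{bases}, together with tame sets $\beta_{\alpha,1}=P_\alpha,\beta_{\alpha,2},\dots,\beta_{\alpha,n_\alpha}$. Each $\beta_{\alpha,i}$ has source $P_\alpha$ and closure inside an open bisection, and the \emph{levels} $r(\beta_{\alpha,i})$ are pairwise disjoint. Let $Y$ be the union of the levels. The castle is \emph{$K$-closed} if every arrow of $K$ with source and range in $Y$ lies in some $\beta_{\alpha,i}\beta_{\alpha,j}^{-1}$.
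\end{defn}

Partitioning the bases into tame sets does not change $Y$ or $K$-closedness.

\begin{prop}\label{prop:tile}
Let $\CG$ be amenable, let $K\subseteq\CG$ be tame and symmetric, and let $\eta>0$. There is a compact set $L\subseteq\CG$ with the following property. For every tame $U\subseteq K\cap X$ with $\cl U\cap I(L)=\varnothing$, there is a $K$-closed tame castle with $Y\subseteq U\subseteq K\cdot Y$ such that
\[
\mu(U\setminus Y)\le2\eta\,\mu(U)
\]
for all open invariant $W$ and all $\mu\in\Inv(W)$ with $\mu(U)<\infty$.
\end{prop}

\begin{proof}
Let $\Delta\ge1$ bound the fibres of $K$. Take a tame function $p$ satisfying \eqref{eq:reiter} with $\eps=\eta/2\Delta$. Put $J=\{p>0\}\{p>0\}^{-1}$ and $L=(\cl K\cup\cl J)^3$, and let $C\ge1$ bound the fibres of $L$. Call two units \emph{adjacent} if an arrow of $K$ joins them.

Each point of $\cl U$ has a neighbourhood that does not contain both ends of any arrow in $L\setminus X$. So $U$ has a finite tame colouring in which distinct points joined by an arrow of $L$ have different colours.

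Let $R\subseteq U$ be tame. Call a nonempty finite set $F\subseteq R$ \emph{good} if any two of its points are joined by an arrow of $J$, and the set $\partial_RF$ of points of $R\setminus F$ adjacent to $F$ has at most $\eta|F|$ elements. Let $B$ be the set of points of $R$ that lie in no good set. We claim that
\begin{equation}\label{eq:half}
\mu(B)\le\mu(R)/2.
\end{equation}
For $z\in X$ and $t>0$, let $F_{z,t}=R\cap r(\{\gamma\in\CG_z:p(\gamma)>t\})$. Each point of $F_{z,t}$ comes from exactly one such $\gamma$, because $U$ misses $I(L)$. If $F_{z,t}$ meets $B$, it is not good, so $|F_{z,t}|\le|\partial_RF_{z,t}|/\eta$. Each point of $\partial_RF_{z,t}$ has the form $r(k\gamma)$ with $k\in K$, $\gamma\in\CG_z$, $r(\gamma)\in R$ and $p(\gamma)>t\ge p(k\gamma)$. Mass transport, used twice, gives
\begin{align*}
\mu(B)&=\iint|F_{z,t}\cap B|\,dt\,d\mu(z)\le\frac1\eta\iint|\partial_RF_{z,t}|\,dt\,d\mu(z)\\
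&\le\frac1\eta\int_R\ \sum_{k\in K\cap\CG_x}\ \sum_{\gamma\in\CG^x}|p(\gamma)-p(k\gamma)|\,d\mu(x)\le\frac{\Delta\eps}\eta\,\mu(R).
\end{align*}
This proves \eqref{eq:half}.

Say that two good sets \emph{conflict} if they intersect or contain adjacent points. Conflicting good sets with the same set of colours are equal. So by running through the finitely many sets of colours, we can tamely select a maximal family of pairwise nonconflicting good sets. Let $Y_R$ be its union. Every point of $R\setminus B$ is joined to $Y_R$ by an arrow of $L$, so $\mu(Y_R)\ge\mu(R)/2C$. The points of $R\setminus Y_R$ adjacent to $Y_R$ have measure at most $\eta\mu(Y_R)$. Remove these points and $Y_R$ from $R$.

Start with $R=U$ and repeat this step $m$ times, where $(1-1/2C)^m\le\eta$. The remaining set has measure at most $\eta\mu(U)$. Use the colouring to select a maximal set of pairwise nonadjacent points in it, and regard these as singletons. Let $Y$ be the union of all selected sets. Then $U\subseteq K\cdot Y$ and $\mu(U\setminus Y)\le2\eta\mu(U)$.

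In each selected set, join the point of least colour to the others by arrows of $J$. After partitioning the base points, these arrows form a tame castle. Distinct selected sets are not adjacent. Within a selected set, an arrow of $K$ agrees with the corresponding arrow of the castle, since otherwise the base point would lie in $I(L)$. So the castle is $K$-closed.
\end{proof}

We recall the definition of \cite[Definition~7.6]{MW}. A minimal groupoid with compact unit space is \emph{almost elementary} if, for every compact $K\subseteq\CG$, nonempty open $O\subseteq X$ and finite open cover $\mathcal V$ of $X$, there are nonempty open castles $\mathcal C\subseteq\mathcal D$ with three properties. First, $(K\cup K^{-1})C$ and $C(K\cup K^{-1})$ lie in $\bigcup\mathcal D$ for all $C\in\mathcal C$. Second, the levels of $\mathcal C$ refine $\mathcal V$. Third, the complement of these levels is subequivalent to $O$.

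\begin{thm}\label{thm:AE}
Let $\CG$ be minimal and amenable, with compact, infinite, finite-dimensional unit space. Then $\CG$ is almost elementary if and only if it is almost principal.
\end{thm}

\begin{proof}
Suppose that $\CG$ is almost elementary. It is effective by \cite[Theorem~7.8]{MW}. By \cite[Lemma~5.6]{MW}, the castle $\mathcal C$ associated with $K=L\cup X$ misses $I(L)$. Its complement has arbitrarily small measure by \cite[Theorem~8.13]{MW}. So \ref{P2} holds.

Conversely, let $\CG$ be almost principal. If $M(\CG)=\varnothing$, then effectiveness and comparison imply almost elementariness \cite[Corollary~8.14]{MW}, and Corollary~\ref{cor:comp} applies. So assume $M(\CG)\ne\varnothing$, and let $K$, $O$ and $\mathcal V$ be given. We may assume that $K$ is tame and symmetric and contains $X$. Let $\Delta$ bound its fibres. By minimality, $\delta=\inf_{\mu\in M(\CG)}\mu(O)$ is positive. Put $\eta=\delta/6\Delta$ and take $L$ from Proposition~\ref{prop:tile}.

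By Lemmas~\ref{lem:P1} and~\ref{lem:reg}, the set $I(L)$ has an open tame neighbourhood $P$ with $\mu(P)\le\eta$ for all $\mu\in M(\CG)$. Apply Proposition~\ref{prop:tile} to $U=X\setminus P$. The tame set $Y_1=\{x:K\cdot x\subseteq Y\}$ satisfies $\mu(X\setminus Y_1)\le3\Delta\eta=\delta/2$. Partition the bases so that each level lies in a member of $\mathcal V$, and is either contained in $Y_1$ or disjoint from it.

Let $\mathcal D$ consist of the nonempty sets $\beta_{\alpha,i}P_\alpha^\circ\beta_{\alpha,j}^{-1}$. Let $\mathcal C$ consist of those with source and range in $Y_1$. The first property follows from $K$-closedness, and the second is clear. Since thin sets are null, the complement of the levels of $\mathcal C$ has measure at most $\delta/2$. Hence $\mathcal C$ is nonempty, and Theorem~\ref{thm:comp} gives the third property.
\end{proof}

\section{Pureness and $\CZ$-stability}\label{sec:Z}

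Until Theorem~\ref{thm:main}, we assume that $\CG$ is amenable and almost principal, with perfect orbits, and we put $A=C_r^*(\CG,\Sigma)$. We replace $\CG$ and $\Sigma$ by their stabilizations. Then every element of $\Cu(A)$ is the class of an element of $A_+$, and the classes $\cu V$ are closed under addition.

\begin{lem}\label{lem:diag}
Let $V\subseteq X$ be open and $m,n\ge1$.
\begin{enumerate}
\item Let $D\subseteq\CG\cdot V$ be compact and $c\in(0,1)$. If $m\mu(D)\le cn\mu(V)$ for all $\mu\in\Inv(\CG\cdot V)$, then $m\cu O\le n\cu V$ for some open $O\supseteq D$.
\item If $U$ is open and $m\cu U\le n\cu V$ with $m>n$, then $\cu U\le\cu V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Passing to the product with a finite pair groupoid, we may assume $m=n=1$. Let $B_1,\dots,B_k$ witness $D\prec V$. The line bundle is trivial over $B_i$, so there is $v_i\in A$ that is nonzero exactly on $B_i$. With $O=\bigcup_is(B_i)$ we get
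\[
\cu O\le\sum_i[v_i^*v_i]=\sum_i[v_iv_i^*]\le\cu V.
\]

(2) For $x\notin\CG\cdot V$, the representation $\pi_x$ annihilates $C_0(V)$, hence also $C_0(U)$. So $U\subseteq\CG\cdot V$. For $\mu\in\Inv(\CG\cdot V)$, mass transport shows that $a\mapsto\int E(a)\,d\mu$ is a lower semicontinuous trace on $A_+$. Its dimension function gives $m\mu(U)\le n\mu(V)$. Now apply (1) to the compact subsets of $U$.
\end{proof}

The key step is that every Cuntz class is diagonal, up to an error which is small relative to the class itself.

\begin{prop}\label{prop:sandwich}
For $x'\ll x$ in $\Cu(A)$ and $M\ge1$, there are open sets $V,O\subseteq X$ with
\[
\cu V\le x,\qquad x'\le\cu V+\cu O,\qquad M\cu O\le\cu V.
\]
\end{prop}

\begin{proof}
Write $x=[a]$ with $0\le a\le1$, and choose $\eps\in(0,1)$ with $x'\le[(a-\eps)_+]$. Take $h$ from Lemma~\ref{lem:fejer} with $\|a-hah\|<\eps/2$, and put $H=\supp h$. Choose an open tame set $U_0\supseteq H$ and a number $\tau\in(0,\eps/10)$ such that $E(a)\ge10\tau$ on $U_0$. Choose a compactly supported self-adjoint section $b$ with $\|a-b\|<\tau$. Let $K$ be a tame symmetric set containing $U_0$ and $\supp b$. Put $\eta=\tau/4M$, and take $L$ from Proposition~\ref{prop:tile}.

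\emph{Step 1: the castle.} By \ref{P2} and Lemma~\ref{lem:P1}, we may apply Lemma~\ref{lem:reg} to the compact set $H\cap I(L)$ and the open set $U_0\setminus I(L)$, with $c=0$ and $c'=\eta$. Let $P$ and $Q$ be the resulting sets. Choose an open tame set $U\supseteq Q\cup(H\setminus P)$ with $\cl U\subseteq U_0\setminus I(L)$. Then
\[
H\subseteq U\cup P\subseteq\CG\cdot U,\qquad\mu(P)\le\eta\mu(U)\quad(\mu\in\Inv(\CG\cdot U)).
\]
Let $(P_\alpha,\beta_{\alpha,i})$ be the castle that Proposition~\ref{prop:tile} provides for $U$. After partitioning the bases, we may choose continuous sections $\sigma_{\alpha,i}$ of modulus one over open bisections containing $\cl{\beta_{\alpha,i}}$, with $\sigma_{\alpha,1}=1$. The self-adjoint matrices
\[
b_\alpha(z)=\bigl((\sigma_{\alpha,i}^*\,b\,\sigma_{\alpha,j})(z)\bigr)_{i,j}\in M_{n_\alpha}
\]
depend continuously on $z\in\cl{P_\alpha}$. Partitioning again, we may assume that on $P_\alpha$ they stay within $\tau$ of one of their values $m_\alpha$.

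Put $O_\alpha=P_\alpha^\circ$ and $Y'=\bigcup_{\alpha,i}\beta_{\alpha,i}\cdot O_\alpha$. The set $Y\setminus Y'$ is contained in a thin set. The sections $\sigma_{\alpha,i}$ give an embedding
\[
B=\bigoplus_\alpha C_0(O_\alpha)\otimes M_{n_\alpha}\subseteq A
\]
whose diagonal is $C_0(Y')$. Since the castle is $K$-closed, $ybz=\bigoplus_\alpha y\,b_\alpha\,z$ for all $y,z\in B$.

Let $e_\alpha$ be the spectral projection of $m_\alpha$ for $(3\tau,\infty)$, and let $\rho_\alpha$ be its rank. We regard $m=\bigoplus m_\alpha$ and $e=\bigoplus e_\alpha$ as multipliers of $B$. The matrix $m_\alpha$ is a compression of $b$ in a regular representation. So $\|m_\alpha\|\le2$, and its diagonal entries are at least $9\tau$. Taking traces gives $9\tau n_\alpha\le2\rho_\alpha+3\tau n_\alpha$, that is,
\begin{equation}\label{eq:rank}
\rho_\alpha\ge3\tau n_\alpha>0.
\end{equation}
Define $V=\bigcup_\alpha\bigcup_{i\le\rho_\alpha}\beta_{\alpha,i}\cdot O_\alpha$.

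\emph{Step 2: the lower bound.} Let $y=\bigoplus_\alpha g_\alpha\otimes e_\alpha$, where $g_\alpha\in C_0(O_\alpha)$ is strictly positive. Then $[y]=\cu V$, and
\[
yay\ge ymy-2\tau y^2\ge\tau y^2.
\]
Hence $\cu V\le[a]$.

\emph{Step 3: the remainder.} An orbit that meets $U$ meets it in an infinite set. As $U\subseteq K\cdot Y$, it meets $Y$ in an infinite set, so it meets $Y'$. By \eqref{eq:rank} it meets $V$. Therefore $\CG\cdot V=\CG\cdot U$, and this set contains the compact set $Z=H\setminus Y'$.

Let $\mu\in\Inv(\CG\cdot V)$ with $\mu(V)<\infty$. By Lemma~\ref{lem:thin} and \eqref{eq:rank}, we have $\mu(Y)=\mu(Y')\le\mu(V)/3\tau$. Since $U\subseteq K\cdot Y$, also $\mu(U)<\infty$. So $\mu(U\setminus Y)\le2\eta\mu(U)$, and in particular $\mu(U)\le2\mu(Y)$. Thus
\[
\mu(Z)\le\mu(P)+\mu(U\setminus Y)\le3\eta\mu(U)\le\frac{2\eta}\tau\mu(V)=\frac{\mu(V)}{2M}.
\]
Lemma~\ref{lem:diag} gives an open set $O\supseteq Z$ with $M\cu O\le\cu V$.

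\emph{Step 4: the upper bound.} Choose $f\in C_c(Y')$ with $0\le f\le1$ and $f=1$ on $H\setminus O$. Put $h_1=f^{1/2}h\in C_c(Y')$ and $h_2=(1-f)^{1/2}h\in C_0(O)$. Since $h^2=h_1^2+h_2^2$, two applications of \eqref{eq:cu} give
\begin{align*}
[(a-\eps)_+]&\le[(hah-\eps/2)_+]=[(a^{1/2}h^2a^{1/2}-\eps/2)_+]\\
&\le[(h_1ah_1-\eps/2)_+]+\cu O.
\end{align*}
Moreover $h_1ah_1\le h_1mh_1+2\tau\le2h_1eh_1+5\tau$, and $5\tau<\eps/2$. By \eqref{eq:cu} again,
\[
(h_1ah_1-\eps/2)_+\precsim h_1eh_1\sim eh_1^2e\precsim y.
\]
So $x'\le\cu V+\cu O$.
\end{proof}

\begin{lem}\label{lem:div}
Let $V'$ and $V$ be open, with $\cl{V'}$ a compact subset of $V$, and let $n\ge1$. There is an open set $R$ with $n\cu R\le\cu V$ and $\cu{V'}\le(n+1)\cu R$.
\end{lem}

\begin{proof}
Choose a tame set $P\supseteq\cl{V'}$ with $\cl P\subseteq V$. Apply Lemma~\ref{lem:tower} to $\cl P$ and $V$, with $M$ large. Put $P'=P\cup\bigcup_jS_j\cdot O$. Partition $P'$ into the sources of finitely many tame bisections with ranges in $O$, beginning with $S_1^{-1},\dots,S_M^{-1}$ on the sets $S_j\cdot O$. This defines a map $P'\to O$. Its fibres are finite, have at least $M$ points, and are ordered by the list of bisections.

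Let $R_0$ consist of the first $\lfloor k/(n+\frac12)\rfloor$ points of each fibre, where $k$ is the size of the fibre. For $M$ large, this number is at least $k/(n+\frac34)$. Then $R_0$ is tame and contains $O$, and mass transport gives
\[
(n+\tfrac12)\mu(R_0)\le\mu(P')\le(n+\tfrac34)\mu(R_0)
\]
for all invariant measures. Put $R=R_0^\circ$. The set $\partial R_0$ is null, $\cl R\subseteq V$, and $\cl{V'}\subseteq\CG\cdot R$. Both inequalities now follow from Lemma~\ref{lem:diag}(1).
\end{proof}

\begin{prop}\label{prop:pure}
$\Cu(A)$ is almost unperforated and fully almost divisible.
\end{prop}

\begin{proof}
Suppose that $(k+1)x\le ky$, and let $x'\ll x$. Choose $x'\ll x''\ll x$ and $y'\ll y$ with $(k+1)x''\le ky'$. Choose $M$ with $M^2(k+1)>(M+1)^2k$. Let $V_1,O_1$ and $V_2,O_2$ be given by Proposition~\ref{prop:sandwich} for $x'\ll x''$ and $y'\ll y$, respectively. For $u=\cu{V_1}+\cu{O_1}$ we have
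\[
M^2(k+1)u\le M(M+1)(k+1)\cu{V_1}\le M(M+1)ky'\le(M+1)^2k\cu{V_2}.
\]
Lemma~\ref{lem:diag}(2) gives $x'\le u\le\cu{V_2}\le y$. Hence $x\le y$, and $\Cu(A)$ is almost unperforated.

Next let $x'\ll x''\ll x$ and $N\ge1$. Choose $M$ and $q$ with $(N+1)Mq>(M+1)(Nq+1)$. Proposition~\ref{prop:sandwich} gives $V$ with $\cu V\le x$ and $Mx''\le(M+1)\cu V$. So $Mx'\le(M+1)\cu{V'}$ for some open $V'$ with compact closure in $V$. Take $R$ from Lemma~\ref{lem:div} with $n=Nq$, and put $y=q\cu R$. Then $Ny\le x$ and $Mqx'\le(M+1)(Nq+1)y$. Multiplying the last inequality by $N+1$ and using almost unperforation, we get $x'\le(N+1)y$. So $\Cu(A)$ is almost divisible.

Finally, write $x=\sup_jx_j$ with $x_j\ll x_{j+1}$. Choose positive integers $p_j,q_j$ with
\[
\frac1{N+1}<\frac{p_j}{q_j+1}<\frac{p_j}{q_j}<\frac{p_{j+1}}{q_{j+1}+1}<\frac1N\qquad\text{for all }j.
\]
Take $z_j$ with $q_jz_j\le x_{j+1}$ and $x_j\le(q_j+1)z_j$, and put $y_j=p_jz_j$. Then $q_jy_j\le p_jx_{j+1}$ and $p_jx_j\le(q_j+1)y_j$. By almost unperforation, $y_j\le y_{j+1}$, $Ny_j\le x$ and $x_j\le(N+1)y_j$. So $y=\sup_jy_j$ satisfies $Ny\le x\le(N+1)y$.
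\end{proof}

\begin{thm}\label{thm:main}
Let $\CG$ be an amenable, almost principal groupoid of finite dimension, and let $\Sigma$ be a twist over $\CG$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\CG$ has perfect orbits;
\item $C_r^*(\CG,\Sigma)$ is pure;
\item $C_r^*(\CG,\Sigma)$ is $\CZ$-stable.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra is separable and nuclear. So (i) implies (ii) by Proposition~\ref{prop:pure}, and it implies (iii) by that proposition and Theorem~\ref{thm:OAI}. We have already noted that (iii) implies (ii).

Suppose that $z$ is isolated in its orbit. It is then isolated in the closure of the orbit, so its isotropy is trivial by \ref{P1}. Take $f\in C_c(X)_+$ with $f(z)=1$ that vanishes on the rest of the orbit. Then $\pi_z(f)$ and $\pi_z((f-\frac12)_+)$ have rank one. The rank in $\pi_z$ is additive and order-preserving on the Cuntz semigroup. So no $y$ satisfies both $2y\le[f]$ and $[(f-\frac12)_+]\le3y$, and (ii) fails.
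\end{proof}

When $\CG$ is minimal, $X$ is compact and infinite, and $\Sigma$ is trivial, (iii) also follows from Theorem~\ref{thm:AE} and \cite[Corollary~13.13]{MW}.

\begin{cor}\label{cor:diag}
Let $A$ be a separable nuclear $C^*$-algebra with a $C^*$-diagonal whose spectrum has finite dimension. Then $A$ is $\CZ$-stable if and only if it has no nonzero elementary ideal-quotient.
\end{cor}

\begin{proof}
We have $A=C_r^*(\CG,\Sigma)$ with $\CG$ principal \cite{Kum,Ren} and amenable \cite{Tak}. If an orbit has an isolated point $z$, the irreducible representation $\pi_z$ has a rank-one operator in its image. This yields an elementary ideal-quotient. Otherwise $A$ is $\CZ$-stable by Theorem~\ref{thm:main}. In that case so are its ideal-quotients \cite{TW}, and none of them is nonzero and elementary.
\end{proof}

\begin{cor}
Let a countable group $\Gamma$ act amenably on a second countable locally compact Hausdorff space $X$ of finite dimension.
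\begin{enumerate}
\item If the action is free, then $C_0(X)\rtimes\Gamma$ is $\CZ$-stable if and only if no orbit has an isolated point.
\item If $X$ is compact, $\Gamma$ is nonamenable, and the action is minimal and topologically free, then $C(X)\rtimes\Gamma$ is a Kirchberg algebra.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is a special case of Theorem~\ref{thm:main}. In (2) there is no invariant probability measure, so $X$ is infinite and the transformation groupoid is almost principal. The crossed product is therefore simple, traceless and $\CZ$-stable. It is purely infinite by \cite[Corollary~5.1]{Ror}.
\end{proof}

\section{Two examples}\label{sec:ex}

We finish by showing that neither amenability nor \ref{P2} can be omitted from Theorem~\ref{thm:main}. Both examples are groupoids of germs on a product of finite sets. Both contain all prefix replacements, and so both are minimal. The first one transfers the argument of Niu and Wang \cite{NW} to a principal groupoid.

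\begin{thm}\label{thm:ex1}
There is a minimal principal groupoid $\CG$ on the Cantor set which is almost finite, and hence almost elementary, such that $C_r^*(\CG)$ is not $\CZ$-stable.
\end{thm}

\begin{proof}
Let $\Gamma$ be the free group on two generators. Choose a strictly decreasing sequence of proper normal subgroups $\Gamma_n$ of finite index with trivial intersection. Put $Q_n=\Gamma/\Gamma_n$, $X_m=\prod_{n>m}Q_n$ and $X=X_0$. A sequence $(q_n)\in X_m$ has a \emph{break} at $n\ge m+2$ if $q_n$ does not project to $q_{n-1}$. For $g\in\Gamma$, let $\theta_g$ multiply on the left by $g$ all coordinates up to and including the first break, or all coordinates if there is no break. This defines a continuous action of $\Gamma$ on each $X_m$.

Consider the maps $vy\mapsto u\,\theta_g(y)$, where $u,v\in\prod_{n\le m}Q_n$ and $y\in X_m$. Each of them is locally of the same form for every larger $m$. So their germs form an ample groupoid $\CG$.

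Suppose that such a map fixes $vy$. If $y$ has a break, the map is a prefix replacement near $vy$, so its germ is trivial. Otherwise $g\in\Gamma_n$ for all $n>m$, so $g=1$, and again the germ is trivial. Thus $\CG$ is principal, and therefore Hausdorff. We write its arrows as pairs $(x,y)$ with source $y$.

Let $\mathcal H_m$ be the compact open subgroupoid of replacements of prefixes of length $m$. A compact set $K$ is covered by the germs of finitely many, say $j$, of the maps above, with prefixes of length at most $m_0$. An arrow of $K$ lies in $\mathcal H_m$ whenever coordinates $m_0+1,\dots,m$ of its source contain a break. Hence
\[
|K\mathcal H_mx\setminus\mathcal H_mx|\le j\,|\mathcal H_mx|\prod_{m_0<n<m}|Q_n|^{-1}\qquad(x\in X).
\]
So $\CG$ is almost finite in the sense of \cite{Mat}. It is almost elementary by \cite[Theorems~9.12 and~10.6]{MW}.

Let $Y\subseteq X$ be the profinite group of sequences without breaks, with Haar measure $\lambda$. Give $s^{-1}(Y)$ the measure obtained by integrating counting measures against $\lambda$. This measure is invariant under the action $h(x,y)=(\theta_hx,hy)$ of $\Gamma$. For each arrow $(x,y)$ with $y\in Y$, there is a unique $c(x,y)\in\Gamma$ such that $x$ and $c(x,y)y$ agree in all but finitely many coordinates. There are two cases.
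\begin{itemize}
\item If $x\in Y$, then $x=c(x,y)y$, and the action of $h$ replaces $c$ by $hch^{-1}$.
\item If $x\notin Y$, then $\theta_h$ changes only finitely many coordinates of $x$, so the action of $h$ replaces $c$ by $ch^{-1}$.
\end{itemize}
Thus $c$ maps $s^{-1}(Y)\setminus Y$ equivariantly to the $\Gamma$-set $\Omega=(\Gamma\setminus\{1\})\sqcup\Gamma$. All stabilizers in $\Omega$ are cyclic. So $\ell^2(\Omega)$ is weakly contained in the regular representation, and it has no almost invariant vectors.

For $a\in A=C_r^*(\CG)$, let $\tilde a(\omega)$ be the $L^2$-norm of $a$ on the fibre over $\omega\in\Omega$. Let $u_h\in A$ be the unitary given by $\theta_h$. Then
\[
\|\tilde a\|_2^2=\int_Y\bigl(E(a^*a)-|E(a)|^2\bigr)\,d\lambda,\qquad\|h\tilde a-\tilde a\|_2\le\|u_hau_h^*-a\|.
\]
Hence $\|\tilde a_n\|_2\to0$ for every bounded central sequence $(a_n)$ in $A$. Consider the unital completely positive map $(a_n)\mapsto(E(a_n)|_Y)$, from the central sequence algebra of $A$ to the quotient of $\ell^\infty(\N,C(Y))$ by the sequences tending to $0$ in $L^2(\lambda)$. It attains equality in the Schwarz inequality, so it is a $*$-homomorphism. Its target is commutative and nonzero. Therefore $\CZ$ does not embed unitally in the central sequence algebra, and $A$ is not $\CZ$-stable \cite{TW}.
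\end{proof}

The algebra in the second example is of the type constructed by Villadsen \cite{Vil}. The point is that its tori can be placed in the isotropy.

\begin{thm}\label{thm:ex2}
There is a minimal, effective, amenable groupoid $\CG$ on the Cantor set such that $\Cu(C_r^*(\CG))$ is not almost unperforated. In particular, $C_r^*(\CG)$ is not $\CZ$-stable.
\end{thm}

\begin{proof}
Put $H_1=\Z^2$, $Q_n=H_n/2^nH_n$ and $H_{n+1}=H_n^{k_n}$, with coordinate embeddings $\iota_j\colon H_n\to H_{n+1}$. Choose the even numbers $k_n$ recursively, so large that
\[
\prod_n\frac{k_n}{k_n+|Q_n|}>\frac12.
\]
Let $\Lambda_n=\{1,\dots,k_n\}\sqcup Q_n$ and $X_n=\prod_{l\ge n}\Lambda_l$. The group $H_n$ acts on $X_n$ by the recursive rules
\[
g(jy)=j\,\iota_j(g)(y)\quad(1\le j\le k_n),\qquad g(qy)=(g+q)y\quad(q\in Q_n).
\]
Let $\CG$ be the groupoid of germs on $X_1$ of the maps $vy\mapsto u\,g(y)$, where $u,v\in\prod_{l<n}\Lambda_l$ and $g\in H_n$.

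Let $g\ne0$, and choose $l_0\ge n$ so that $2^{l_0}$ exceeds the absolute values of the entries of $g$. Then $g$ moves every sequence whose first letter from some $Q_l$ has $l\ge l_0$. Every sequence with no such letter at all is a limit of these. On the remaining sequences, $g$ is locally a prefix replacement, determined by the coordinates before $l_0$. So the set where $g$ has trivial germ is clopen. It follows that $\CG$ is Hausdorff. As a groupoid of germs, it is effective.

Put $K_n=\prod_{l<n}k_l$ and $m_n=\prod_{l<n}|\Lambda_l|$, so that $K_n>m_n/2$. Let
\[
A_n=M_{m_n}(C^*(H_n))=M_{m_n}\bigl(C((\T^2)^{K_n})\bigr).
\]
Send $e_{uv}\otimes g$ to the indicator function of the set of germs of $vy\mapsto u\,g(y)$. This defines $*$-homomorphisms $A_n\to C_r^*(\CG)$. They are compatible with the connecting maps induced by
\[
g\mapsto\operatorname{diag}(\iota_1(g),\dots,\iota_{k_n}(g),\lambda_n(g)),
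\]
where $\lambda_n$ is the regular representation of $Q_n$. Together their images are dense.

The connecting maps consist of coordinate projections and evaluations at the points of order dividing $2^n$. These points become dense. So every nonzero element of $A_n$ eventually acquires a nonzero constant direct summand, and $\varinjlim A_n$ is simple. Therefore $C_r^*(\CG)=\varinjlim A_n$. This algebra is nuclear, so $\CG$ is amenable.

Let $p\in M_2(A_1)$ represent a line bundle on $\T^2$ with nonzero first Chern class. A bundle of rank $4$ over $\T^2$ has a trivial subbundle of rank $3$, so $3[1]\le4[p]$. Let $q\in A_2$ be a constant projection of rank $m_2/2$. Then $6[q]\le4[p]$.

If the Cuntz semigroup were almost unperforated, $q$ would be subequivalent to $p$ at some stage $n$. There, $p$ is the direct sum of a trivial bundle and the pullbacks of the line bundle from the $K_n$ factors. So its Chern class $c_{K_n}$ is nonzero. But $q$ would give a trivial subbundle of rank $m_n/2$, whose complement has rank $m_n/2<K_n$. This forces $c_{K_n}=0$, a contradiction.
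\end{proof}

\end{document}
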